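\documentclass{article}

\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Env}{\mathrm{Env}}
\newcommand{\Free}{\mathrm{Free}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Tr}{\mathbf{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\demph}[1]{\textbf{\textup{#1}}}
\newcommand{\smallheading}[1]{\subsubsection*{#1}}
\newenvironment{prooflike}[1]{\begin{trivlist}\item\textbf{#1}\ }
{\hfill\ensuremath{\Box}\end{trivlist}}
\newenvironment{proof}{\begin{prooflike}{Proof}}{\end{prooflike}}

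\title{The generic idempotent in every dimension,\\
and the acyclicity of the braided Thompson group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\sloppy

\maketitle

\begin{abstract}
We determine the $E_n$-monoidal $\infty$-category freely generated by an object
$A$ and an equivalence $A^{\otimes d} \to A$.  For $n \geq 2$, the automorphism
group of $A$ has the homology of a component of the $n$-fold loop space of a
Moore space.  In particular, the braided Thompson group $bV$ is acyclic.  We
also obtain a universal property of Thompson's group $T$, the homology of the
ribbon Thompson groups, and homological stability for braided and symmetric
operad groups with a calculus of fractions.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper concerns the symmetries of an object that is equivalent to a tensor
power of itself.  Fiore and Leinster~\cite{FL} proved that in the monoidal
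category freely generated by an object $A$ and an isomorphism $A \otimes A \to
A$, the automorphism group of $A$ is Thompson's group $F$.  We extend their
theorem to $\infty$-categories whose tensor product is governed by an arbitrary
operad.  We then use the extended theorem to compute the homology of the
automorphism group when the tensor product is braided or $E_n$-monoidal.

Informally, we let copies of $A$ move around in $\R^n$ while they split and
merge.  On a line they cannot pass one another, and the symmetries form $F$.
In the plane they braid, giving the group $bV$ of Brin~\cite{Brin} and
Dehornoy~\cite{Deh}.  In infinitely many dimensions they give Thompson's group
$V$.  The dimensions in between give groups with higher homotopy.

\begin{thm} \label{thm:main}
Let $1 \leq n \leq \infty$, $d \geq 2$ and $r \geq 1$.  Let $\cat{A}$ be the
$E_n$-monoidal $\infty$-category freely generated by an object $A$ and an
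equivalence $A^{\otimes d} \to A$.
\begin{enumerate}
\item[(a)] There is a fibre sequence
\[
\colim_{j} \Conf_{r d^j}(\R^n) \to B\Aut_{\cat{A}}(A^{\otimes r}) \to BV_{d,r}.
\]
For $n = 1, 2, \infty$, the group $\Aut_{\cat{A}}(A^{\otimes r})$ is equivalent
to the discrete group $F_{d,r}$, $bV_{d,r}$, $V_{d,r}$, respectively.
\item[(b)] If $n \geq 2$, there is an acyclic map
\[
B\Aut_{\cat{A}}(A^{\otimes r}) \to \Omega^n_0 \bigl(S^n \cup_{d-1} e^{n+1}\bigr).
\]
\end{enumerate}
\end{thm}
For $n = \infty$, the Moore space in~(b) is to be read as the mod $(d-1)$ Moore
spectrum.  When $d = 2$ it is contractible.  So (b) fails for $n = 1$, since
$F$ has abelianization $\Z^2$, while for $n = 2$ it answers a question raised
by Skipper and Wu~\cite{SkW}:

\begin{cor} \label{cor:bV}
The braided Thompson group $bV$ is acyclic: $H_i(bV; \Z) = 0$ for all $i > 0$.
More generally, for all $d \geq 2$ and $r \geq 1$,
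\[
H_*(bV_{d,r}; \Z) \cong H_*\bigl(\Omega^2_0(S^2 \cup_{d-1} e^3); \Z\bigr).
\]
\end{cor}

We prove Theorem~\ref{thm:main} by proving more general statements.  The first
describes the generic idempotent for every operad.

\begin{thm} \label{thm:operad}
Let $\cat{O}$ be an operad and $\theta \in \cat{O}(a, \ldots, a; a)$ an
operation of arity $d \geq 2$.  Let $\cat{A}$ be the $\cat{O}$-monoidal
$\infty$-category freely generated by a $\theta$-idempotent object.  Then for
each colour $c$,
\[
\cat{A}_c \simeq \cat{O}(\emptyset; c) \amalg \coprod_{r=1}^{d-1}
\Bigl( \colim_j \cat{O}(\underbrace{a, \ldots, a}_{r d^j}; c) \Bigr)_{hV_{d,r}},
\]
where the maps in the colimit substitute $\theta$ into every input.  In
particular, in the monoidal category with cyclic trace freely generated by an
object $A$ and an isomorphism $A \otimes A \to A$, the automorphism group of
$\tr(A)$ is Thompson's group $T$.
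\end{thm}
Fiore and Leinster left open whether $T$ has a characterization like theirs.
Theorem~\ref{thm:operad} supplies one, and Proposition~\ref{propn:noT} explains
why it refers to $\tr(A)$ rather than to $A$.

The other two statements extend part~(b).

\begin{thm} \label{thm:labels}
Let $H$ be a group and $\phi: H \to H \wr B_d$ a homomorphism.  Let $W$ be the
coequalizer of the identity and the self-map $\phi^\flat$ of $\Sigma^2 (BH_+)$
induced by $\phi$.  Then for each $r \geq 1$ there is an acyclic map
$B(bV_{d,r}(\phi)) \to \Omega^2_0 W$.  In particular, the ribbon groups
$RV_{2,r}$ and $RV^+_{2,r}$ are acyclic, and so is $bV_{2,r}(\phi)$ for every
$H$ when $\phi$ is the diagonal.
\end{thm}

\begin{thm} \label{thm:stability}
Let $\cat{Q}$ be a one-coloured braided or symmetric operad of sets, with no
nullary operations and at least one operation of arity $\geq 2$.  Suppose that
its category of operators $\cat{S}$ has a calculus of fractions, and let $G_r$
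be its operad groups.  Then for each $r \geq 1$ there is an acyclic map $BG_r
\to \Omega_0 B|\cat{S}|$, and $G_r \to G_{r+1}$ is an isomorphism on integral
homology in all degrees.
\end{thm}

\smallheading{Related work}

Besides proving their theorem for $F$, Fiore and Leinster state without proof
the analogues for $F_{d,r}$, $V$ and $bV$, all for ordinary categories.  The
absence of higher homotopy when $n = 1$ is in substance a theorem of
Farley~\cite{Far} on the diagram groups of Guba and Sapir~\cite{GS}.  The
description of $T$ by annular or cylindrical diagrams~\cite{GS,Belk} is the
combinatorial counterpart of our trace.  Operad groups are due to
Thumann~\cite{Thu}.  The construction of free algebras as classifying spaces of
categories is treated in general by Batanin and Berger~\cite{BB}.

The case $n = \infty$ of Theorem~\ref{thm:main}(b) is the theorem of Szymik and
Wahl~\cite{SzW}, which includes the acyclicity of $V$.  They prove stability
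using highly connected simplicial complexes, and find the stable homology by
comparison with a homotopy colimit of symmetric monoidal categories.  Our
Lemma~\ref{lemma:W} is the $E_n$ version of that second step, which Delarue has
also carried out by scanning~\cite{Del}.  Far-reaching generalizations in the
symmetric setting are due to Li~\cite{Li} and to Kupers, Lemann, Malkiewich,
Miller and Sroka~\cite{KLMMS}.  Palmer and Wu~\cite{PW} deduce from Li's work
that labelled Thompson groups are acyclic.  The symmetric case of
Theorem~\ref{thm:stability} overlaps with these results.

Less was known in the braided setting.  Skipper and Wu~\cite{SkW} prove
stability for the ribbon groups, but do not compute the stable homology, and
they point out that their method does not apply directly to $bV_{d,r}$.  The
group $bV$ is perfect, but it has infinite-dimensional second bounded
cohomology~\cite{FLZ}, so Corollary~\ref{cor:bV} has no bounded analogue.  To
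our knowledge, Theorem~\ref{thm:main}(b) is new for all $2 \leq n < \infty$.

Two ideas in our proof have well-known precedents.  The spaces of splittings in
Lemmas~\ref{lemma:cut} and~\ref{lemma:idem} are versions of the $E_1$-splitting
complexes of Galatius, Kupers and Randal-Williams~\cite{GKRW}.  The conclusion
of Lemma~\ref{lemma:idem} is an analogue for spaces of Wodzicki's
$H$-unitality~\cite{Wod}.

\smallheading{}

The terms used above are explained in~\S\ref{sec:term}, and the theorems are
proved in~\S\ref{sec:proof}.  The standard results on which the proofs rely are
stated in the Appendix.  The main new argument is the proof of
Proposition~\ref{propn:acyclic}.

\section{Terminology}
\label{sec:term}

We use the language of~\cite{HTT,HA}.  Spaces are identified with
$\infty$-groupoids, and fibres and colimits are meant in the homotopical sense.
A map is \demph{acyclic} if all its fibres have the integral homology of a
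point.  Such a map induces isomorphisms on homology with all local
coefficients.  A subscript $0$ on a loop space denotes the identity component.

An $\infty$-category $\cat{X}$ has a \demph{core} $\cat{X}^\simeq$, obtained by
discarding the non-invertible maps, and a \demph{classifying space}
$|\cat{X}|$, obtained by inverting them.  For an object $X$, the component of
$X$ in $\cat{X}^\simeq$ is $B\Aut_{\cat{X}}(X)$.

\smallheading{Thompson groups}

Fix $d \geq 2$.  Trees are finite, rooted, planar and $d$-ary, and a
\demph{caret} is a tree with $d$ leaves.  Trees form a poset $\Tr$ under
root-preserving inclusion, and any two have a union.  A \demph{forest} is a
finite sequence of trees.

An element of $V_{d,r}$ is represented by a triple $(\tau, \pi, \tau')$, where
$\tau$ and $\tau'$ are forests with $r$ roots and $\pi$ is a bijection between
their leaves.  Triples are identified under \demph{expansion}: attach carets to
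two corresponding leaves, and match the new leaves in order.  To multiply two
triples, expand them until the middle forests agree and compose the bijections.
Requiring $\pi$ to preserve the order or the cyclic order of the leaves defines
the subgroups $F_{d,r}$ and $T_{d,r}$.  The groups $F$, $T$ and $V$ are the
cases $d = 2$, $r = 1$; see~\cite{CFP}.

The \demph{braided} group $bV_{d,r}$ is defined in the same way, except that
$\pi$ is a braid and expansion replaces a strand by $d$ parallel
strands~\cite{Brin,Deh,AC}.  We write $bV = bV_{2,1}$.

More generally, take a homomorphism $\phi: H \to H \wr B_d = H^d \rtimes B_d$.
Let the strands of $\pi$ carry labels in $H$, and let expansion replace a
strand labelled $h$ by the labelled braid $\phi(h)$.  This defines a group
$bV_{d,r}(\phi)$.  The \demph{diagonal} is $\phi(h) = (h, \ldots, h; 1)$.  If
$H$ is infinite cyclic on $t$ and $\Delta \in B_d$ is the half twist, then
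\begin{equation} \label{eq:ribbon}
\phi(t) = (t, \ldots, t; \Delta^\varepsilon)
\end{equation}
gives the \demph{ribbon group} $RV_{d,r}$ for $\varepsilon = 1$ and its oriented
version $RV^+_{d,r}$ for $\varepsilon = 2$~\cite{SkW}.  The braided
R\"over--Nekrashevych groups of~\cite{SZ} are further examples.

\smallheading{Monoidal $\infty$-categories}

Unless stated otherwise, `operad' means $\infty$-operad, possibly with several
colours.  An \demph{$\cat{O}$-monoidal $\infty$-category} $\cat{M}$ is an
$\cat{O}$-algebra in $\infty$-categories.  It has an $\infty$-category
$\cat{M}_c$ for each colour $c$ and a functor for each operation.  Monoidal
functors preserve this structure up to coherent equivalence.

The space of $k$-ary operations of the little cubes operad $E_n$ is equivalent
to the ordered configuration space $\Conf_k(\R^n)$.  For ordinary categories,
$E_1$-, $E_2$- and $E_\infty$-monoidal mean monoidal, braided monoidal and
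symmetric monoidal.  The free $E_n$-space on a space $K$ is
\[
\Free(K) = \coprod_{k \geq 0} \bigl(\Conf_k(\R^n) \times K^k\bigr)/\Sigma_k,
\]
and we call $k$ the \demph{weight}.  For $n = 2$ and $K = BH$, the part of
weight $k$ is $B(H \wr B_k)$.

We also use an operad of sets with two colours $a$ and $o$.  Its operations
$(a, \ldots, a) \to a$ are the total orders on the inputs, its operations $(a,
\ldots, a) \to o$ are the cyclic orders on the inputs, and its only other
operation is the identity of $o$.  (The empty set has one cyclic order.)  We
call its algebras in categories \demph{monoidal categories with cyclic trace}.
Such an algebra is a monoidal category $\cat{M}_a$ with a functor $\tr:
\cat{M}_a \to \cat{M}_o$ and coherent natural isomorphisms $\tr(X \otimes Y)
\cong \tr(Y \otimes X)$.

\smallheading{Freely generated}

Let $\theta \in \cat{O}(a, \ldots, a; a)$.  A \demph{$\theta$-idempotent object}
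of $\cat{M}$ is an object $A \in \cat{M}_a$ with an equivalence $\alpha:
\theta(A, \ldots, A) \to A$.  We say that $\cat{A}$ is \demph{freely generated}
by such an object if
\begin{quote}
for every $\cat{O}$-monoidal $\infty$-category $\cat{M}$, evaluation at $(A,
\alpha)$ is an equivalence from the space of monoidal functors $\cat{A} \to
\cat{M}$ to the space of $\theta$-idempotent objects of $\cat{M}$.
\end{quote}
In Theorem~\ref{thm:main}, $\theta$ is the $d$-fold tensor product.  If
$\cat{A}$ turns out to be an ordinary category, it is also free among ordinary
categories.

For $\cat{O} = E_n$ we need a version for families.  Let $K$ be a space and
$\phi: K \to \Free(K)$ a map landing in weight $d$.  Any functor $A: K \to
\cat{M}$ extends to a monoidal functor $\tilde{A}: \Free(K) \to \cat{M}$.  A
\demph{$\phi$-idempotent family} is such a functor with a natural equivalence
$\alpha: \tilde{A} \circ \phi \to A$.  When $K$ is a point, this is the previous
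notion.  We write $\phi^\flat$ for the self-map of $\Sigma^n (K_+)$ adjoint to
\[
K \xrightarrow{\ \phi\ } \Free(K) \to \Omega^n \Sigma^n (K_+).
\]

\smallheading{Operad groups}

A braided operad of sets $\cat{Q}$ is like a symmetric one, but with $B_m$
rather than $\Sigma_m$ acting on the set $\cat{Q}_m$ of $m$-ary operations.  Its
\demph{category of operators} $\cat{S}$ is the braided monoidal category whose
objects are the natural numbers and whose maps are given by
\begin{equation} \label{eq:operators}
\cat{S}(m, k) = \coprod_{m_1 + \cdots + m_k = m}
(\cat{Q}_{m_1} \times \cdots \times \cat{Q}_{m_k})
\times_{B_{m_1} \times \cdots \times B_{m_k}} B_m.
\end{equation}
Thus a map is a braid followed by a juxtaposition of operations.  The
\demph{operad groups} are $G_r = \pi_1(|\cat{S}|, r)$, and the homomorphism $G_r
\to G_{r+1}$ is induced by $- \otimes 1$.  The symmetric case is the same, with
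permutations in place of braids.  See~\cite{Thu} for details and examples.

\section{Proof of the Theorems}
\label{sec:proof}

The proof has two halves.  In the first we follow the plan of~\cite{FL},
applying a sequence of left adjoints to a signature and describing the result
of each (Figure~\ref{fig:steps}).  We add one more left adjoint at the end,
group completion.  In the second half we show that this last step leaves the
homology of the non-unit components unchanged.

\begin{figure}[ht]
\[
\text{signature}
\xrightarrow{\text{free operad}} \cat{P}
\xrightarrow{\text{envelope}} \cat{D}
\xrightarrow{\ |-|\ } \cat{A}
\xrightarrow{\text{group completion}} Z
\]
\caption{The sequence of constructions}
\label{fig:steps}
\end{figure}

We treat two cases together:
\begin{enumerate}
\item[(I)] $\cat{O}$ and $\theta$ are arbitrary, and $K$ is a point;
\item[(II)] $\cat{O} = E_n$, and $K$ and $\phi$ are arbitrary.
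\end{enumerate}
The signature has $K$ as its space of colours, and has one $d$-ary operation
with output $b$ for each $b \in K$.  In case~(I), the inputs are $d$ ordered
copies of the only colour, and we send the operation to $\theta$.  In
case~(II), $\phi(b)$ is a configuration of $d$ labelled points; the labels are
the inputs, and we send the operation to the underlying configuration.  Let
$\cat{P}$ be the free operad on this signature, with the resulting map $\cat{P}
\to \cat{O}$, and put
\[
\cat{D} = \Env_{\cat{O}}(\cat{P}), \qquad \cat{A} = |\cat{D}|.
\]

\begin{propn} \label{propn:univ}
$\cat{A}$ is the $\cat{O}$-monoidal $\infty$-category freely generated by a
$\theta$-idempotent object in case~\textup{(I)}, and by a $\phi$-idempotent
family in case~\textup{(II)}.
\end{propn}

\begin{proof}
The functors $|-|$ and $(-)^\simeq$ are left and right adjoint to the inclusion
of spaces into $\infty$-categories.  All three preserve finite products, so the
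adjunctions lift to $\cat{O}$-algebras.  Hence for any $\cat{M}$,
\begin{align*}
\Map^\otimes(\cat{A}, \cat{M})
&\simeq \Map^\otimes(\cat{A}, \cat{M}^\simeq)
\simeq \Map^\otimes(\cat{D}, \cat{M}^\simeq) \\
&\simeq \{\text{maps of operads $\cat{P} \to \cat{M}^\simeq$ over $\cat{O}$}\}.
\end{align*}
Since $\cat{P}$ is free, such a map of operads consists of a $K$-indexed family
of objects together with a lift of each generating operation.  This is an
idempotent object or family in $\cat{M}$.
\end{proof}

First step: the operations of $\cat{P}$ with a given output are the trees.  So
the $\infty$-category $\cat{F} = \cat{P}^\act$ has finite families of colours as
its objects, and forests, directed from leaves to roots, as its maps.  Its
slices are posets:
\begin{equation} \label{eq:slices}
\cat{F}_{/(b_1, \ldots, b_k)} \simeq (\Tr^\op)^k.
\end{equation}

Second step: for each colour $c$ there is a right fibration $\cat{D}_c \to
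\cat{F}$.  Its fibre over a family is the space of operations of $\cat{O}$ from
the image of that family to $c$.  In particular, the slices of $\cat{D}_c$ are
also given by~\eqref{eq:slices}.  In case~(II), the core of $\cat{F}$ is
$\coprod_k (K^k)_{h\Sigma_k}$, so the monoidal map $\Free(K) \to \cat{D}^\simeq$
is an equivalence.

Third step: we describe $\cat{A} = |\cat{D}|$, beginning with case~(I).

\begin{prooflike}{Proof of Theorem~\ref{thm:operad}}
Here $\cat{F}$ is an ordinary category.  Its objects are finite sets, and a map
$S' \to S$ is an $S$-indexed family of trees with a bijection from $S'$ to the
leaves.  By the second step, $\cat{A}_c$ is the colimit of the presheaf $G$ on
$\cat{F}$ whose value at a $k$-element set is the space $\cat{O}(a, \ldots, a;
c)$ of $k$-ary operations.

By~\eqref{eq:slices}, $\cat{F}$ has a calculus of fractions.  Let $\ell: \cat{F}
\to \cat{V}$ be its groupoid of fractions.  A fraction from $r$ to $r$ is a
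triple $(\tau, \pi, \tau')$ up to expansion, so $\Aut_{\cat{V}}(r) = V_{d,r}$.
Attaching a caret adds $d - 1$ leaves, so the components of $\cat{V}$ are those
of $0, 1, \ldots, d-1$.

Every map in $\cat{F}$ is epic, so $\ell$ is faithful and $\ell \downarrow r$ is
a cofiltered preorder.  Each of its objects receives a map from a forest with
$r$ roots, and hence from the complete forest of depth $j$ for large $j$.  So
for $r \geq 1$, the left Kan extension of $G$ to $\cat{V}^\op$ has value
$\colim_j G(r d^j)$ at $r$, and at $0$ it has value $G(0)$.  Taking the colimit
over $\cat{V}^\op$ gives the stated formula.  It also shows that for any $r \geq
1$, the part of $\cat{A}_c$ over the component of $r$ is $(\colim_j
G(rd^j))_{hV_{d,r}}$.

Now take the operad for cyclic traces, with $c = o$.  An element of $\colim_j
G(rd^j)$ is a forest with $r$ roots and a cyclic order on its leaves, up to
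expansion.  The group $V_{d,r}$ acts transitively on these, because it contains
all permutations of the leaves of any forest.  The stabilizer of the standard
cyclic order is $T_{d,r}$.  So $\cat{A}_o$ is an ordinary groupoid in which
$\Aut(\tr(A^{\otimes r})) \cong T_{d,r}$.  The same argument with total orders
shows that $\cat{A}_a$ is an ordinary groupoid in which $\Aut(A^{\otimes r})
\cong F_{d,r}$.
\end{prooflike}

\begin{lemma} \label{lemma:braided}
In case~\textup{(II)}, let $n = 2$ and $K = BH$, and let $\phi$ be given by a
homomorphism $H \to H \wr B_d$.  Then the component of $\cat{A}$ containing the
object of weight $r \geq 1$ is $B(bV_{d,r}(\phi))$.
\end{lemma}

\begin{proof}
We have $\cat{D}^\simeq \simeq \coprod_m B(H \wr B_m)$.  The space $\cat{D}(m,
k)$ is the fibre over $m$ of $(\cat{D}_{/k})^\simeq \to \cat{D}^\simeq$, and
$(\cat{D}_{/k})^\simeq$ is the set of forests with $k$ roots.  So $\cat{D}$ is an
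ordinary category, and each map $m \to k$ is uniquely of the form $\alpha_\tau
\circ \pi$.  Here $\pi \in H \wr B_m$, and $\alpha_\tau$ is the composite of
copies of $\alpha$ prescribed by a forest $\tau$.

By naturality of $\alpha$ and of the braiding, moving a labelled braid past a
caret replaces the corresponding strand, labelled $h$, by $\phi(h)$.  Hence the
fractions $\alpha_\tau \circ \pi \circ \alpha_{\tau'}^{-1}$ are identified and
multiplied exactly as the triples defining $bV_{d,r}(\phi)$ are.  Finally,
$\cat{D}$ has a calculus of fractions by~\eqref{eq:slices}, so $|\cat{D}|$ is
the classifying space of its groupoid of fractions.
\end{proof}

\begin{prooflike}{Proof of Theorem~\ref{thm:main}(a)}
Apply the proof of Theorem~\ref{thm:operad} to $\cat{O} = E_n$.  The space
$(\colim_j \Conf_{rd^j}(\R^n))_{hV_{d,r}}$ is connected: for $n \geq 2$ because
the configuration spaces are, and for $n = 1$ by the transitivity noted above.
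It is therefore $B\Aut_{\cat{A}}(A^{\otimes r})$, which gives the fibre
sequence.  The case $n = 1$ is the calculation with total orders.  The case $n =
2$ is Lemma~\ref{lemma:braided} with $H$ trivial.  For $n = \infty$ the fibre is
contractible.
\end{prooflike}

For $3 \leq n < \infty$ the fibre is $(n-2)$-connected.  Its $(n-1)$st homology
is nonzero, since forgetting points gives homotopy retractions of the maps in
the colimit.  So $\Aut_{\cat{A}}(A^{\otimes r})$ has $\pi_0 = V_{d,r}$ and
$\pi_{n-2} \neq 0$.

The next result shows that $T$ cannot occur as $\Aut(A)$ in any kind of
monoidal category that retains the symmetries $F$.

\begin{propn} \label{propn:noT}
Let $\mu: M \otimes M \to M$ be an isomorphism in a monoidal category.  If the
induced homomorphism $F \to \Aut(M)$ is injective, then $\Aut(M) \not\cong T$.
\end{propn}

\begin{proof}
The endomorphisms $g \mapsto \mu (g \otimes 1) \mu^{-1}$ and $g \mapsto \mu (1
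\otimes g) \mu^{-1}$ of $\Aut(M)$ have commuting images.  Both are nontrivial,
because they restrict to injective endomorphisms of $F$.  If $\Aut(M) \cong T$,
then since $T$ is simple and nonabelian, they embed $T \times T$ in $T$.  As $T$
contains an involution, it would then contain $(\Z/2)^2$.  But finite groups of
orientation-preserving homeomorphisms of the circle are cyclic.
\end{proof}

Fourth step: we find the group completion.

\begin{lemma} \label{lemma:W}
In case~\textup{(II)}, the group completion of $\cat{A}$ is $\Omega^n W$, where
$W$ is the coequalizer of the identity and $\phi^\flat$ in pointed spaces
\textup{(}or in spectra, if $n = \infty$\textup{)}.
\end{lemma}

\begin{proof}
Let $N$ be a pointed space or spectrum.  By Proposition~\ref{propn:univ}, an
$E_n$-map $\cat{A} \to \Omega^n N$ amounts to a map $A: K \to \Omega^n N$ with a
homotopy $\tilde{A} \circ \phi \simeq A$.  By adjunction, this is a map $f:
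\Sigma^n (K_+) \to N$ with a homotopy $f \circ \phi^\flat \simeq f$, that is, a
map $W \to N$.  These equivalences of mapping spaces are natural in $N$, so $B^n
\cat{A} \simeq W$.
\end{proof}

We turn to the second half of the proof.  Call an $E_n$-monoidal
$\infty$-category $\cat{D}$ a \demph{forest category} if it satisfies the
following conditions.
\begin{enumerate}
\item[(F1)] The core of $\cat{D}$ is $\Free(K)$ for some space $K$.  Moreover,
$\cat{D}$ is the disjoint union of a terminal category, containing the unit, and
the full subcategory $\cat{D}_+$ of objects of positive weight.
\item[(F2)] For all $D, D' \in \cat{D}_+$, the functor $\otimes: \cat{D}_{/D}
\times \cat{D}_{/D'} \to \cat{D}_{/D \otimes D'}$ is an equivalence.
\item[(F3)] For all $D \in \cat{D}_+$ and $k \geq 1$, the maps to $D$ from
objects of weight $\geq k$ span a full subcategory of $\cat{D}_{/D}$ with
contractible classifying space.
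\end{enumerate}
The $\infty$-category $\cat{D}$ constructed in case~(II) is a forest category.
Indeed, (F1) and~(F2) follow from the second step and~\eqref{eq:slices}, and
(F3) holds because the forests with given roots and at least $k$ leaves form a
directed poset.

\begin{propn} \label{propn:acyclic}
Let $n \geq 2$ and let $\cat{D}$ be a forest category.  Put $Y = |\cat{D}_+|$,
and let $Z$ be the group completion of $|\cat{D}|$.  Then $Y \to Z$ is acyclic
if and only if the semigroup $\pi_0 Y$ is a group.  This is always so when $K$
is connected.
\end{propn}

We need three lemmas.  For a space $Y$ with a coherently associative
multiplication, not necessarily unital, consider the semi-simplicial space with
$Y^{p+2}$ in degree $p \geq 0$, whose face maps multiply adjacent factors.
Write $Y \otimes_Y Y$ for its colimit.  This is the normalized form of the bar
construction $B(Y, \{1\} \amalg Y, Y)$, and multiplication gives a map $Y
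\otimes_Y Y \to Y$.

The first lemma expresses the fact that a generic configuration can be cut in
two by a hyperplane.

\begin{lemma} \label{lemma:cut}
Let $C$ be the part of $\Free(K)$ of positive weight.  The fibres of $C
\otimes_C C \to C$ over points of weight $k$ are $(k-3)$-connected.
\end{lemma}

\begin{proof}
We may assume that $n$ is finite, since the case $n = \infty$ follows by passing
to the colimit.  Use the Moore model of $C$: a point is a number $l > 0$
together with a nonempty $K$-labelled configuration in $(0, l) \times \R^{n-1}$,
and the product is juxtaposition.  A point of $C^{p+2}$ is then a point of $C$
together with walls at first coordinates $t_0 < \cdots < t_p$, such that no
point of the configuration lies on a wall and each of the $p + 2$ slabs is
occupied.  The face maps delete walls.

The fibres do not change if we number the $k$ points and discard the labels.  So
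let $E$ be the manifold of pairs consisting of $l > 0$ and an ordered
configuration of $k$ points in $(0, l) \times \R^{n-1}$.  Let $E_p$ be the
corresponding space with $p + 1$ walls.  We must show that $\colim_p E_p \to E$
is $(k-2)$-connected.

For a nonempty proper subset $S \subset \{1, \ldots, k\}$, let $U_S \subseteq E$
be the open set on which every point indexed by $S$ has smaller first coordinate
than every other point.  If $U_S$ meets $U_{S'}$, then $S$ and $S'$ are nested.
Recording only which points lie to the left of each wall gives a map
\[
E_p \to \coprod_{S_0 \subsetneq \cdots \subsetneq S_p}
U_{S_0} \cap \cdots \cap U_{S_p},
\]
compatible with the face maps.  It is a homotopy equivalence, as we see by
sliding each wall to the middle of the gap that contains it.  The targets form
the \v{C}ech complex of the sets $U_S$, ordered by any total order refining
inclusion.  Hence $\colim_p E_p \simeq \bigcup_S U_S$
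by~\cite[Proposition~4G.2]{Hat}.

The complement of this union is the locus where all $k$ first coordinates agree.
It is either empty or a closed submanifold of codimension $k - 1$.  By general
position, the inclusion of the union into $E$ is $(k-2)$-connected.
\end{proof}

In a forest category we may assume that the weight is as large as we like, and
the estimate becomes an equivalence.

\begin{lemma} \label{lemma:idem}
Let $\cat{D}$ be a forest category and $Y = |\cat{D}_+|$.  Then $Y \otimes_Y Y
\to Y$ is an equivalence.
\end{lemma}

\begin{proof}
By~(F2), each functor $\otimes: \cat{D}_+^{p+2} \to \cat{D}_+$ is a right
fibration.  Together these are classified by a semi-simplicial presheaf
$L_\bullet$ on $\cat{D}_+$, and the colimit of the presheaf $L_p$ is
$|\cat{D}_+^{p+2}| = Y^{p+2}$.  Put $L = \colim_p L_p$.  Interchanging colimits
identifies the map in the statement with
\begin{equation} \label{eq:L}
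\colim_{\cat{D}_+^\op} L \to \colim_{\cat{D}_+^\op} *.
\end{equation}

The fibres of a right fibration can be computed on cores.  So by~(F1), $L_p(D)$
is the fibre of $C^{p+2} \to C$ over $D$.  Colimits of spaces commute with
pullback, so $L(D)$ is the fibre of $C \otimes_C C \to C$ over $D$.  By
Lemma~\ref{lemma:cut}, $L(D) \to *$ is $(k-2)$-connected whenever $D$ has weight
$\geq k$.

By~(F3) and Quillen's Theorem~A, neither colimit in~\eqref{eq:L} changes if we
restrict to the objects of weight $\geq k$.  A colimit of $(k-2)$-connected maps
is $(k-2)$-connected.  Thus \eqref{eq:L} is $(k-2)$-connected for every $k$.
\end{proof}

The last lemma is where we use commutativity.  The idea is that any range in
which stabilization is known to be a homology equivalence can be enlarged.

\begin{lemma} \label{lemma:double}
Let $n \geq 2$, and let $X = \{1\} \amalg Y$ be an $E_n$-space in which $Y$ is
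closed under multiplication.  Suppose that $\pi_0 Y$ is a group and that $Y
\otimes_Y Y \to Y$ is an equivalence.  Then the map $\gamma$ from $Y$ to the
group completion $Z$ of $X$ is acyclic.
\end{lemma}

\begin{proof}
Since $\pi_0 Y$ is a group, $\gamma$ is bijective on $\pi_0$.  Choose a point
$x$ in the component of $Y$ that is the identity of this group, and a path from
$\gamma(x)$ to $1$.

We work in the $E_n$-monoidal $\infty$-category of spaces over $Z$.  There $Y$
is a non-unital $E_n$-algebra, and our choices give a map from the unit object
to $Y$.  So left and right multiplication by $x$ are maps $\lambda, \rho: Y \to
Y$ over $Z$.  They are homotopic over $Z$, because the multiplication of $Y$ is
invariant under the braiding and braiding with the unit object is trivial.

Write $Y_z$ for the fibre of $\gamma$ over $z$.  The abelian group $\pi_1(Z, z)$
acts transitively on $\pi_0 Y_z$.  An equivariant self-map of such a set is a
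translation, so $\lambda$ is bijective on $\pi_0 Y_z$.

Let $J$ be the parametrized spectrum $z \mapsto \Sigma^\infty_+ Y_z$, and let $R
= \one \oplus J$ be the algebra obtained in the same way from $X$.  By
hypothesis, multiplication is an equivalence of $R$-bimodules
\[
J \otimes_R J \simeq J.
\]
The cofibre $J/\lambda$ is a right $R$-module, and the cofibre $J/\rho$ is a
left $R$-module.  Taking the cofibre of left multiplication by $x$ on both sides
of the equivalence, and then that of right multiplication by $x$, gives
\begin{equation} \label{eq:double}
(J/\lambda) \otimes_R (J/\rho) \simeq (J/\lambda)/\rho.
\end{equation}

We prove by induction that $J/\lambda$ is $m$-connective for all $m \geq 1$.
The case $m = 1$ holds because $\lambda$ is surjective on $\pi_0 J$.  Suppose
that $J/\lambda$ is $m$-connective.  Then so is $J/\rho$, as $\lambda \simeq
\rho$.  Since $R$ is connective, the left-hand side of~\eqref{eq:double} is
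$2m$-connective.  Now $2m > m$, so $\pi_m((J/\lambda)/\rho) = 0$, and therefore
$\rho$ acts surjectively on $\pi_m(J/\lambda)$.  On the other hand, at each
point of $Z$ there is an exact sequence
\[
0 \to \operatorname{coker}(\lambda \mid \pi_m J) \to \pi_m(J/\lambda) \to
\ker(\lambda \mid \pi_{m-1} J) \to 0
\]
compatible with $\rho$.  On the outer terms $\rho$ acts as zero, since it agrees
with $\lambda$ on $\pi_* J$.  So $\rho^2 = 0$ on $\pi_m(J/\lambda)$.  A
surjective nilpotent endomorphism exists only on the zero group, so
$\pi_m(J/\lambda) = 0$.  This completes the induction.

Hence $\lambda$ and $\rho$ are equivalences of $J$, and $\rho: Y_z \to Y_z$ is a
homology equivalence for every $z$.  Every element of $\pi_0 X$ divides $[x]$,
and $Xx \subseteq Y$.  So by the group completion theorem, the map
\[
\colim \bigl( Y \xrightarrow{\rho} Y \xrightarrow{\rho} \cdots \bigr) \to Z
\]
is acyclic.  Its fibre over $z$ is $\colim (Y_z \xrightarrow{\rho} Y_z
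\xrightarrow{\rho} \cdots)$, which has the same homology as $Y_z$.  Thus $Y_z$
has the homology of a point.
\end{proof}

\begin{prooflike}{Proof of Proposition~\ref{propn:acyclic}}
If $\pi_0 Y$ is a group, then $Y \to Z$ is acyclic by Lemmas~\ref{lemma:idem}
and~\ref{lemma:double}.  The converse holds because an acyclic map is bijective
on $\pi_0$.  If $K$ is connected, then $\pi_0 Y$ is generated by the class $g$
of an object of weight $1$, and (F3) gives $g^k = g$ for some $k \geq 2$.  So
$\pi_0 Y$ is a quotient of the cyclic group of order $k - 1$.
\end{prooflike}

Final step: we put the two halves together.  In case~(II), with $n \geq 2$ and
$K$ connected, Proposition~\ref{propn:acyclic} and Lemma~\ref{lemma:W} show that
each non-unit component of $\cat{A}$ maps acyclically to a component of
$\Omega^n W$.  All components of $\Omega^n W$ are equivalent to $\Omega^n_0 W$.

\begin{prooflike}{Proof of Theorem~\ref{thm:main}(b) and Corollary~\ref{cor:bV}}
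When $K$ is a point, $\phi^\flat: S^n \to S^n$ has degree $d$.  Its coequalizer
with the identity is $S^n \cup_{d-1} e^{n+1}$, which proves~(b).  The corollary
is the case $n = 2$, since $S^2 \cup_1 e^3$ is a disc.
\end{prooflike}

\begin{prooflike}{Proof of Theorem~\ref{thm:labels}}
Take $n = 2$ and $K = BH$.  The first assertion follows from the final step and
Lemma~\ref{lemma:braided}.  If $\phi$ is the diagonal, then $\phi^\flat$ is the
smash product of $BH_+$ with a degree $d$ map of $S^2$.  Hence
\[
W \simeq (S^2 \cup_{d-1} e^3) \wedge BH_+,
\]
which is contractible for $d = 2$.

For the ribbon groups, $\Sigma^2 (BH_+) \simeq S^2 \vee S^3$.  Write $\iota_2$
and $\iota_3$ for the two inclusions, where $\iota_3$ corresponds to the loop
$t$, and $\eta$ for the Hopf map into $S^2$.  Then $\phi^\flat \iota_2 = d
\iota_2$, and $\phi^\flat \iota_3$ is the image of the loop~\eqref{eq:ribbon} in
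$\pi_3(S^2 \vee S^3)$.  Each label $t$ contributes $\iota_3$, and each positive
crossing contributes the same generator $\pm\eta$ of $\pi_3 S^2$~\cite{Seg}.
The half twist has $\binom{d}{2}$ crossings.  So, after changing the sign of
$\iota_3$ if necessary, $W$ is obtained from $S^2 \vee S^3$ by attaching a
$3$-cell and a $4$-cell along
\[
(d-1)\,\iota_2 \qquad \text{and} \qquad
(d-1)\,\iota_3 + \varepsilon \tbinom{d}{2} \eta.
\]
For $d = 2$ this space is simply connected and has trivial reduced homology, so
it is contractible.
\end{prooflike}

\begin{prooflike}{Proof of Theorem~\ref{thm:stability}}
We check that $\cat{S}$ is a forest category, with $n = 2$.  The symmetric case
is identical, with $n = \infty$.

Since there are no nullary operations, a map $m \to k$ exists only if $m \geq
k$, and there are no maps between $0$ and a positive integer.  The isomorphisms
are the braids labelled by elements of the group $U$ of invertible unary
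operations.  So (F1) holds with $K = BU$.

For~(F2), every map into $k + k'$ is an isomorphism followed by a juxtaposition
of maps into $k$ and $k'$.  This gives essential surjectivity.  Now let $f, g$
be maps into $k$ and $f', g'$ maps into $k'$, and suppose that $(g \otimes g')
\circ u = f \otimes f'$.  Let $m$ and $m'$ be the domains of $f$ and $f'$.
Write $u$ as a braid followed by a juxtaposition of operations.
By~\eqref{eq:operators}, the braid lies in $B_m \times B_{m'}$, and so $u = v
\otimes v'$.  Also by~\eqref{eq:operators}, $\otimes$ is injective on pairs of
maps with given domains and codomains.  Hence $v$ and $v'$ are unique, $gv = f$,
and $g'v' = f'$.  This gives full faithfulness.

The subcategory in~(F3) is a sieve in a slice of $\cat{S}$.  It is nonempty,
because we can iterate an operation of arity $\geq 2$.  By the calculus of
fractions it is cofiltered, and hence contractible.

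The calculus of fractions also shows that the component of $r$ in $|\cat{S}|$ is
$BG_r$.  By Proposition~\ref{propn:acyclic}, it maps acyclically to a component
of $Z = \Omega B|\cat{S}|$.  The map $BG_r \to BG_{r+1}$ lies over a translation
of $Z$, which is an equivalence.  It is therefore a homology isomorphism.
\end{prooflike}

\appendix

\section{Appendix: Some higher-categorical structures}

We collect here the general results quoted in~\S\ref{sec:proof}.

\smallheading{Free operads}
A signature consists of a space of colours and a space of operations, each
operation having an output colour and a finite family of input colours.  The
forgetful functor from operads to signatures has a left adjoint.  The free
operad has the same colours as the signature.  Its space of operations is the
space of trees with edges labelled by colours and vertices labelled compatibly
by operations, and composition is grafting~\cite{GHK}.  If there is exactly one
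$d$-ary operation with each output, then the labels are determined by the colour
of the root, so the operations with a given output form the set $\Tr$.

\smallheading{Envelopes}
For an operad $\cat{P}$, let $\cat{P}^\act$ be the $\infty$-category of finite
families of colours and active maps, that is, families of operations.  For a map
of operads $\cat{P} \to \cat{O}$, there is an $\cat{O}$-monoidal
$\infty$-category $\Env_{\cat{O}}(\cat{P})$ such that monoidal functors from it
to $\cat{M}$ correspond to maps of operads $\cat{P} \to \cat{M}$ over $\cat{O}$.
Its $\infty$-category of colour $c$ is
\[
\cat{P}^\act \times_{\cat{O}^\act} (\cat{O}^\act)_{/c}.
\]
The projection to $\cat{P}^\act$ is a right fibration and carries tensor
products to disjoint unions~\cite[\S 2.2.4]{HA}.

\smallheading{Right fibrations}
A functor $q: \cat{E} \to \cat{X}$ is equivalent to a right fibration if and
only if $\cat{E}_{/E} \to \cat{X}_{/qE}$ is an equivalence for all $E$.  Right
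fibrations over $\cat{X}$ are equivalent to presheaves of spaces on $\cat{X}$,
and $|\cat{E}|$ is the colimit of the corresponding
presheaf~\cite[\S 2.2.1 and Corollary~3.3.4.6]{HTT}.

We use Quillen's Theorem~A in the following form~\cite[Theorem~4.1.3.1]{HTT}.
If $i: \cat{X}' \to \cat{X}$ is a functor such that $|i \downarrow X|$ is
contractible for all $X \in \cat{X}$, then restriction along $i$ does not change
the colimit of any presheaf.

\smallheading{Fractions}
An ordinary category $\cat{X}$ has a \demph{calculus of fractions} if every
cospan can be completed to a commutative square, and if whenever $gf = gf'$
there is a map $w$ with $fw = f'w$.  This says that every slice is cofiltered.
Every nonempty sieve in a slice is then cofiltered too.

In this situation, the maps in the free groupoid $\ell: \cat{X} \to \cat{G}$ are
spans modulo common refinement, and $\ell f = \ell f'$ if and only if $fw = f'w$
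for some $w$~\cite[Chapter~I]{GZ}.  It follows that each category $\ell
\downarrow G$ is cofiltered, so that $|\cat{X}| \simeq |\cat{G}|$ by Theorem~A.

\smallheading{Spaces and spectra over an $E_n$-space}
If $Z$ is an $E_n$-space, then spaces over $Z$ form an $E_n$-monoidal
$\infty$-category.  The tensor product of $Y \to Z$ and $Y' \to Z$ is $Y \times
Y' \to Z \times Z \to Z$, and the $E_n$-algebras are the $E_n$-spaces over
$Z$~\cite[\S 2.2.2]{HA}.

Parametrized spectra, that is, functors from $Z$ to spectra, are $E_n$-monoidal
under Day convolution.  The fibrewise functor $\Sigma^\infty_+$ is monoidal and
preserves colimits~\cite{ABG}.  A parametrized spectrum is
\demph{$m$-connective} if all its values have $\pi_i = 0$ for $i < m$.  The
values of a Day convolution are colimits of smash products, so the tensor
product of an $m$-connective and an $m'$-connective object is $(m +
m')$-connective.  The bar construction shows that the same holds for tensor
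products over a connective algebra.

\smallheading{Group completion}
The functor $\Omega^n$ from pointed spaces to $E_n$-spaces has a left adjoint
$B^n$, with spectra in place of pointed spaces when $n = \infty$.  The unit $X
\to \Omega^n B^n X$ is the group completion, and its target is equivalent to
$\Omega BX$; see~\cite{May} and~\cite[\S 5.2.6]{HA}.

We use the group completion theorem of McDuff and Segal~\cite{MS} in the form
proved by Randal-Williams~\cite[Theorem~1.1]{RW}.  Let $X$ be a homotopy
commutative topological monoid, and let $x \in X$ be such that every element of
$\pi_0 X$ divides a power of $[x]$.  Then the canonical map to $\Omega BX$ from
the telescope of $X$ under right multiplication by $x$ is acyclic.

\end{document}
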